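\documentclass[12pt]{report}

\usepackage{latexsym}
\usepackage{times}
\usepackage{amsfonts, amsmath, amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\db}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\fin}{\hfill$\Box$\medskip}

\title{General Entire Solution of Nonlinear Cauchy-Riemann Equations and
Minimizing Solutions of Nonlinear Laplace Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the Nonlinear Cauchy-Riemann equation $w_{\bar z}=\frac{i}{2}\overline{G(w)}$ and
the Nonlinear Laplace equation $\Delta w=\overline{G'(w)}G(w)$, which follows from it, for an
arbitrary nonconstant entire function $G$. For every bounded solution of the second equation
in the plane we prove the sharp estimate $2\max(|w_z|,|w_{\bar z}|)\le |G(w)|$. From it we
derive the converse implication: a bounded solution satisfies the first order equation, up to
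a rotation or reflection, if and only if it minimizes the energy. Then we find all bounded
solutions of the first order equation. They are in one-to-one correspondence with the points of
a simplicial complex, whose simplices are the sets of zeros of $G$ pairwise joined by kinks.
For a polynomial of degree at least two boundedness is automatic. This classifies the entire
minimizers of the planar Allen-Cahn system with potential $|G|^2$, for any number and any
multiplicities of the zeros. The classification was known for cubic polynomials with three
pairwise joined simple zeros, by the work of Ao, Fei, Wei and Yan.
\end{abstract}

\tableofcontents

\chapter{Introduction}

\section{Nonlinear Cauchy-Riemann Equations}

It is known that, for an analytic function $G$, every solution of the Nonlinear Cauchy-Riemann
(NCR) equation
\begin{equation}
\frac{\partial w}{\partial\bar z}=\frac{i}{2}\,\overline{G(w)} \label{ncr}
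\end{equation}
satisfies the Nonlinear Laplace equation
\begin{equation}
\Delta w=\overline{G'(w)}\,G(w). \label{nl}
\end{equation}
This is the main theorem of Parlakg\"or\"ur and Pashaev \cite{PP}, who integrated (\ref{ncr})
for $G=e^w$ and obtained from it Liouville's general solution. In physics (\ref{ncr}) is the
Bogomol'nyi equation for domain wall junctions \cite{GT,CHT}, also called the
$\zeta$-instanton equation \cite{GMW}. Equation (\ref{nl}) is the Allen-Cahn system with energy
$$E(w,R)=\int_{\D_R}\left(|\nabla w|^2+|G(w)|^2\right)dx\,dy,\qquad \D_R=\{|z|<R\}.$$
A classical solution defined on the whole plane is called \emph{entire}. It is called
\emph{minimizing} if $E(w,R)\le E(v,R)$ for every $R$ and every Lipschitz function $v$ equal
to $w$ on $|z|=R$.

Two questions arise. Which solutions of (\ref{nl}) come from (\ref{ncr})? And what is the
general entire solution of (\ref{ncr})? Ao, Fei, Wei and Yan \cite{AFWY} recently classified
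the minimizing solutions of (\ref{nl}) and the entire solutions of (\ref{ncr}) when $G$ is a
cubic polynomial with three simple zeros, pairwise joined by one-dimensional solutions. Here we
answer both questions for bounded solutions and every nonconstant entire $G$: the first one in
Theorems 1 and 3, and the second one in Theorem 4. A comparison with \cite{AFWY} and other
recent work is given in Chapter 6.

\section{Notation}

Everywhere below $G$ is a nonconstant entire function and $Z$ is its set of zeros. We put
$$\partial=\partial_x-i\partial_y,\qquad \db=\partial_x+i\partial_y,\qquad H=-iG,$$
so that $\Delta=\partial\db$, and equations (\ref{ncr}), (\ref{nl}) become
$$\db w=\overline{H(w)},\qquad \Delta w=\overline{H'(w)}H(w).$$
We fix a primitive $W$ of $H$ and write $p(w)=\overline{W(w)}$. Plane vectors are identified
with complex numbers. Thus $q\cdot z=\re(\bar qz)$, and $\nabla U=\db U$ for real $U$. The
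letters $C$ and $\kappa$ denote positive constants which may change from line to line.

By interior elliptic estimates \cite{GiT}, solutions are smooth, and a uniformly bounded family
of entire solutions has uniformly bounded derivatives of every order. So every sequence in such
a family has a subsequence converging locally, with all derivatives, to an entire solution. We
refer to this property as \emph{compactness}.

\section{Boundedness of Solutions}

We will use twice the classical estimate of Keller and Osserman \cite{Ke,Os}.

\medskip
\textbf{Lemma 1.} Let $\alpha>1$ and $\rho_0\ge0$. If $\rho$ is a $C^2$ function on the disk
$|z-z_0|\le r$, and $\Delta\rho\ge\kappa\rho^\alpha$ wherever $\rho>\rho_0$, then
$\rho(z_0)\le\rho_0+Cr^{-2/(\alpha-1)}$, where $C=C(\alpha,\kappa)$.

\textbf{Proof}: Let $\mu=2/(\alpha-1)$ and $v=Cr^\mu(r^2-|z-z_0|^2)^{-\mu}$, where
$\kappa C^{\alpha-1}=4\mu(\mu+1)$. Then $\Delta v\le\kappa v^\alpha$, and $v\to\infty$ at the
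boundary. At a positive maximum of $\rho-\rho_0-v$ the Laplacian of this function would be
positive. Hence $\rho\le\rho_0+v$. \fin

\textbf{Corollary 1.} If $G$ is a polynomial of degree $n\ge2$, then all entire solutions of
(\ref{nl}) are bounded by one constant.

\textbf{Proof}: For large $|w|$ we have
$\Delta|w|^2\ge2\re\big(\overline{wG'(w)}G(w)\big)\ge\kappa|w|^{2n}$. We apply Lemma 1 to
$\rho=|w|^2$ and let $r\to\infty$. \fin

\chapter{Nonlinear Laplace Equation}

\section{Main Theorem}

\textbf{Theorem 1.} Let $w$ be a bounded entire solution of (\ref{nl}). Then
\begin{equation}
|\partial w|\le|G(w)|,\qquad |\db w|\le|G(w)|. \label{est}
\end{equation}
Either $w$ is identically equal to a zero of $G$, or $G(w)$ vanishes nowhere. If the second
inequality is an equality at one point, then
\begin{equation}
\db w=\zeta\,\overline{H(w)} \label{zeta}
\end{equation}
in the whole plane, with a constant $\zeta$, $|\zeta|=1$. The same holds for the first
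inequality, with $\partial$ in place of $\db$.

\textbf{Proof}: \emph{Step 1. An identity.} We denote
$$A=\partial w,\quad B=\db w,\quad h=H(w),\quad h_1=H'(w),\quad h_2=H''(w),$$
$$Q_1=|A|^2-|h|^2,\qquad Q_2=|B|^2-|h|^2.$$
The equation and the chain rule give
\begin{equation}
\db A=\partial B=\bar h_1h,\quad \partial h=h_1A,\quad \db h=h_1B,\quad
\partial\bar h=\bar h_1\bar B,\quad \db\bar h=\bar h_1\bar A. \label{rules}
\end{equation}
Therefore
\begin{equation}
\db Q_1=A\,\overline{\partial A}-h_1\bar hB,\qquad
\partial Q_2=B\,\overline{\db B}-h_1\bar hA. \label{dQ}
\end{equation}
We apply $\partial$ to the first formula. Since
\begin{eqnarray*}
\partial\big(\overline{\partial A}\big)&=&\db(h_1\bar h)\;=\;h_2\bar hB+|h_1|^2\bar A,\\
\partial(h_1\bar hB)&=&h_2\bar hAB+|h_1|^2\left(|B|^2+|h|^2\right),
\end{eqnarray*}
the terms with $h_2$ cancel, and
$$\Delta Q_1=|\partial A|^2+|h_1|^2\left(|A|^2-|B|^2-|h|^2\right).$$
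Now we multiply by $|A|^2$ and substitute $|A|^2|\partial A|^2=|\db Q_1+h_1\bar hB|^2$. The
terms without derivatives of $Q_1$ factorize,
$$|h|^2|B|^2+|A|^4-|A|^2|B|^2-|A|^2|h|^2=Q_1(Q_1-Q_2),$$
and we get
\begin{equation}
|A|^2\Delta Q_1=|\nabla Q_1|^2+2\re\big(\bar h_1h\bar B\,\db Q_1\big)+|h_1|^2Q_1(Q_1-Q_2).
\label{key}
\end{equation}
The reflection $z\to\bar z$ preserves (\ref{nl}) and interchanges $Q_1$ and $Q_2$.

\emph{Step 2. The inequalities.} Suppose that $M=\sup\max(Q_1,Q_2)>0$. By compactness we can
replace $w$ by a limit of its translates, reflected if necessary, for which $Q_1(0)=M$ and
$Q_1,Q_2\le M$ everywhere. The function $v=M-Q_1$ is nonnegative, and $Q_2-Q_1\le v$. Near
any zero of $v$ we have $|A|^2\ge Q_1>0$, so that (\ref{key}) gives
\begin{equation}
\Delta v\le C(|\nabla v|+v). \label{smp}
\end{equation}
By the strong maximum principle $Q_1\equiv M$. Then (\ref{key}) gives $h_1(Q_1-Q_2)\equiv0$.
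The zeros of $H'$ are isolated, and $w$ is not constant on any open set, because $A\ne0$. So
$h_1\ne0$ on a dense set, and $Q_2\equiv M$.

Now $|A|=|B|>0$, and the second formula in (\ref{dQ}) gives $\bar B\,\db B=\bar h_1h\bar A$.
Hence
$$\db\left(\frac AB\right)=\frac{\bar h_1h\,(|B|^2-|A|^2)}{B^2\bar B}=0.$$
An analytic function of modulus one is constant. Therefore $w$ depends only on one variable
$\tau=z\cdot e$, where $|e|=1$, and
$$w''=\frac12\nabla g(w),\qquad |w'|^2=g(w),\qquad g=|G|^2+M.$$
By Jacobi's principle, $w(\tau)$ traces a geodesic of the conformal metric $g(w)|dw|^2$. Its
length is $\int g\,d\tau=\infty$. This metric on $\C$ is complete, since $g\ge M$, and its
Gaussian curvature is
$$-\frac{\Delta\ln g}{2g}=-\frac{2M|G'|^2}{g^3}\le0.$$
By the Cartan-Hadamard theorem every geodesic is a shortest path between any two of its points.
So a geodesic of infinite length is unbounded. This contradiction proves (\ref{est}).

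\emph{Step 3. Zeros.} From (\ref{est}) we have
\begin{equation}
|\nabla w|^2=\frac12\left(|A|^2+|B|^2\right)\le|G(w)|^2. \label{modica}
\end{equation}
If $w(z_0)=a\in Z$, then $|\nabla w|\le C|w-a|$. Gronwall's inequality on the lines through
$z_0$ gives $w\equiv a$.

\emph{Step 4. Equality.} We may assume that $h$ vanishes nowhere. Near a zero of the nonnegative
function $v=-Q_2$ we have $B\ne0$, and the reflected identity (\ref{key}) again gives
(\ref{smp}). So if $Q_2$ vanishes at one point, it vanishes identically. Then $B=\zeta\bar h$
with a smooth function $\zeta$ of modulus one. By (\ref{rules}),
$$\bar h_1h=\partial B=\bar h\,\partial\zeta+\zeta\bar h_1\bar B=\bar h\,\partial\zeta+\bar h_1h.$$
Thus $\partial\zeta=0$, and $\zeta$ is constant. The case of $Q_1$ follows by reflection. \fin

If $w$ satisfies (\ref{zeta}), then $w(\zeta z)$ satisfies (\ref{ncr}). So we have a converse
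of the theorem of \cite{PP} which can be checked at a single point.

\medskip
\textbf{Corollary 2.} A bounded entire solution of (\ref{nl}) becomes a solution of (\ref{ncr})
after a rotation or reflection of the plane if and only if one of the inequalities (\ref{est})
is an equality at some point.

\medskip
Inequality (\ref{modica}) is the estimate which Modica \cite{Mo} proved for scalar equations.
For general systems it is false \cite{Sm}. The use of translates in Step 2 follows the scalar
proofs \cite{Mo,CGS}. A similar pair of inequalities, whose equality cases are first order
equations, was used by Taubes for vortices \cite{Ta}.

\chapter{Conformal Metric and Convex Polygon}

\section{Flat Conformal Metric}

On the $w$-plane we consider the conformal metric $|G(w)|^2|dw|^2$ and its distance
$$d(a,b)=\inf\int_a^b|G(w)|\,|dw|.$$
Since the zeros of $G$ are isolated, $d$ defines the usual topology. The metric is the pullback
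of the Euclidean one by $p$. Hence $|p(a)-p(b)|\le d(a,b)$, with equality when $a$ and $b$ lie
in a small neighborhood of a point which is not in $Z$.

\section{Convex Potential}

Let $w$ be a bounded entire solution of (\ref{nl}). By (\ref{rules}) we have
$\db|h|^2=\partial(\bar AB)$. So there is a complex function $\Pi$ with $\partial\Pi=|h|^2$ and
$\db\Pi=\bar AB$. Since $\partial\Pi$ is real, the vector field $\Pi$ has zero curl, and
$\Pi=\nabla U$ for a real function $U$. Thus
\begin{equation}
2\,d(\nabla U)=|h|^2dz+\bar AB\,d\bar z,\qquad \Delta U=|G(w)|^2. \label{U}
\end{equation}
The function $U$ is defined up to an affine function. The eigenvalues of its Hessian are
\begin{equation}
\frac12\left(|h|^2\pm|A||B|\right), \label{eig}
\end{equation}
so that $U$ is convex by Theorem 1. This is the potential of the stress-energy tensor, whose
convexity under Modica's estimate was observed by Smyrnelis \cite{Sm}.

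We compare (\ref{U}) with $2\,dw=A\,dz+B\,d\bar z$. The terms with $dz^2$ and $d\bar z^2$ in
the two quadratic forms $|d(\nabla U)|^2$ and $|h|^2|dw|^2$ coincide, and we find
\begin{equation}
|d(\nabla U)|^2=|G(w)|^2|dw|^2+\frac14\,Q_1Q_2\,|dz|^2. \label{metric}
\end{equation}
By Theorem 1 the last term is nonnegative. Up to rotation and reflection, it vanishes exactly
for solutions of the NCR equation.

\section{Polygon of a Solution}

\textbf{Theorem 2.} Let $w$ be a bounded entire solution of (\ref{nl}), not identically equal
to a zero of $G$. Suppose that $\nabla U$ is bounded, and let $P$ be the closure of its range.

\begin{enumerate}
\item[(a)] Either $P$ is a segment, $w$ depends on one variable, and the range of $\nabla U$
is the open segment; or $P$ is a convex polygon and $\nabla U$ is a diffeomorphism of the plane
onto its interior.

\item[(b)] We have $w=\sigma(\nabla U)$, where $\sigma:P\to\C$ is continuous and
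\begin{equation}
d(\sigma(q),\sigma(q'))\le|q-q'|. \label{short}
\end{equation}
If $Q_1Q_2>0$ everywhere, then $P$ is a polygon, and (\ref{short}) is strict whenever $q\ne q'$
and the open segment $(q,q')$ lies in the interior of $P$.

\item[(c)] Let $q$ be a vertex of $P$. Then $\sigma(q)\in Z$, and $U-q\cdot z$ is bounded below.
Moreover, $w(z)\to\sigma(q)$ when $z\to\infty$ with $z/|z|$ in a compact subset of the open
normal cone of $P$ at $q$.
\end{enumerate}

\textbf{Proof}: \emph{Step 1. The map $\sigma$.} Suppose that the Hessian of $U$ is degenerate
at some point. By (\ref{eig}), both inequalities (\ref{est}) are equalities there. By Theorem 1,
$A/\bar h$ and $B/\bar h$ are constants of modulus one. So $w$ depends only on one variable
$\tau=z\cdot e$, and (\ref{U}) becomes $d(\nabla U)=e|h|^2d\tau$. Thus $\nabla U$ runs
monotonically over an open segment $\Omega$. Otherwise the Hessian is positive everywhere, and
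$\nabla U$ is a diffeomorphism onto an open convex set $\Omega$ \cite[Theorem 26.5]{Ro}.

In both cases $w=\sigma(\nabla U)$, with $\sigma$ smooth on $\Omega$. By (\ref{metric}),
$\sigma$ does not increase the length of curves, and it strictly decreases it if $Q_1Q_2>0$.
Since $\Omega$ is convex and $\sigma$ is bounded, $\sigma$ extends continuously to $P$, and (b)
follows once we know that $P$ has finitely many vertices.

\emph{Step 2. Extreme points.} For a unit vector $e$, let $P_e$ be the face of $P$ on which
$q\cdot e$ is maximal. By convexity, $(\nabla U(z)-\nabla U(z'))\cdot(z-z')\ge0$ for all $z,z'$.
Dividing by $|z|$, we see that
\begin{equation}
\mbox{as $|z|\to\infty$, $z/|z|\to e$, every limit point of $\nabla U(z)$ lies in $P_e$.}
\label{face}
\end{equation}
If $P_e=\{q\}$, then $\nabla U\to q$ uniformly on the unit disk centered at $se$, as
$s\to\infty$. By the divergence theorem, the integral of $\Delta U=|G(w)|^2$ over this disk
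tends to zero. Hence $\sigma(q)\in Z$. Such exposed points are dense among the extreme points
\cite[Theorem 18.6]{Ro}. So $\sigma$ maps all extreme points of $P$ into $Z$.

\emph{Step 3. Decay.} The compact set $\sigma(P)$ contains finitely many zeros. We choose
$\delta\in(0,1)$ so that for each such zero $a$, of multiplicity $k$,
$$\re\big(\overline{(w-a)G'(w)}\,G(w)\big)\ge\kappa|w-a|^{2k}\qquad\mbox{for } |w-a|<\delta.$$
We call a direction $e$ \emph{regular} if $\sigma(P_e)$ lies in one of these open disks.

Let $e$ be regular. By (\ref{face}), $|w-a|<\delta$ at all distant points of some cone around
$e$. There the function $\rho=|w-a|^2$ satisfies $\Delta\rho\ge\kappa\rho^{k+1/2}$. We apply
Lemma 1 with $\rho_0=0$ on disks of radius proportional to $|z|$. At distant points of a
narrower cone this gives
$$\Delta U\le C\rho^k\le C|z|^{-2-\varepsilon},\qquad \varepsilon=\frac{2}{2k-1}.$$
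By convexity the whole Hessian has the same bound. Integrating along rays and circular arcs,
we find a point $q$ such that
\begin{equation}
|\nabla U(z)-q|\le C|z|^{-1-\varepsilon} \label{decay}
\end{equation}
in this cone. By (\ref{face}), $q\in P_{e'}$ for all $e'$ in an open arc around $e$. Therefore
$P_{e'}=\{q\}$ on this arc.

\emph{Step 4. Vertices.} If $e$ is not regular, then by Step 2 the face $P_e$ is a segment whose
ends are mapped into $Z$. By uniform continuity of $\sigma$, its length is bounded below
independently of $e$. So only finitely many directions are not regular. On each arc between
them $P_e$ is one fixed point, by Step 3. Hence $P$ is a segment or a polygon.

Let $q$ be a vertex, $P_e=\{q\}$ and $f=U-q\cdot z$. By (\ref{decay}), $f(se)$ has a finite
limit as $s\to\infty$, and for every $z$
$$f(z)\ge f(se)+\nabla f(se)\cdot(z-se)\longrightarrow\lim_{s\to\infty}f(se).$$
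The last assertion of (c) follows from (\ref{face}). \fin

The map $\sigma$ is an analog of Reshetnyak's majorization of a closed curve by a convex plane
domain \cite{Re}.

\chapter{Minimizing Solutions}

\section{Comparison with Partitions}

Let $w$ be as in Theorem 2, and let $P$ be a polygon with vertices $q_1,\dots,q_m$ in cyclic
order. We put $a_j=\sigma(q_j)$. The side $[q_j,q_{j+1}]$ has length $l_j$ and outer unit normal
$n_j$. The open normal cone $N_j$ at $q_j$ lies between $n_{j-1}$ and $n_j$.

By a \emph{partition} we mean a division of the unit disk by finitely many segments $\Gamma_i$,
which meet only at their ends and reach the unit circle exactly at the points $n_j$. Every
region is labelled by a zero of $G$, and the region along the arc of the circle in $N_j$ is
labelled by $a_j$. The \emph{weight} $d_i$ of $\Gamma_i$ is the distance $d$ between the labels
on its two sides.

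\medskip
\textbf{Lemma 2.} If $w$ is minimizing, then for every partition
\begin{equation}
\sum_jl_j\le\sum_id_i\,|\Gamma_i|. \label{part}
\end{equation}

\textbf{Proof}: By (\ref{eig}), in polar coordinates we have
$|\nabla w|^2\ge|A||B|\ge\Delta U-2U_{rr}$. Therefore
$$E(w,R)\ge2\int_{\D_R}(\Delta U-U_{rr})=2\int_0^{2\pi}\big(U(Re^{i\theta})-U(0)\big)\,d\theta.$$
By (\ref{face}), $U(Re^{i\theta})/R$ converges boundedly to the support function of $P$. By
Cauchy's formula the integral of this function is the perimeter. So
\begin{equation}
E(w,R)\ge2R\sum_jl_j-o(R). \label{lower}
\end{equation}

The upper bound is the usual construction from the theory of phase transitions \cite{Ba}. Fix
$\varepsilon>0$. For each $i$ we take an almost shortest path between the two labels and run
it with speed $(|G|^2+\eta)^{1/2}$, where $\eta>0$ is small. This gives a Lipschitz function
$\gamma_i(\tau)$, equal to the two labels for $\tau\le-T$ and for $\tau\ge T$, with
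$$\int\left(|\gamma_i'|^2+|G(\gamma_i)|^2\right)d\tau\le2d_i+\varepsilon.$$
We dilate the partition by $R$. In the strip of half-width $T$ along $R\Gamma_i$ we define $v$
as $\gamma_i$ of the signed distance to $R\Gamma_i$. Outside the strips $v$ is the label of the
region. This definition is consistent except in disks of a fixed radius around the ends of the
segments. We multiply $v$ by a cutoff function which vanishes in these disks and equals one at
distance $1$ from them. Then $v$ and $\nabla v$ are bounded independently of $R$, and
$$E(v,R)\le R\sum_i(2d_i+\varepsilon)|\Gamma_i|+O(1).$$

In the annulus $R-1<|z|<R$ we interpolate linearly in $|z|$ between $v$ and $w$. The energy
density there is bounded. By Theorem 2(c) and (\ref{modica}), it tends to zero uniformly outside
any fixed angular neighborhood of the directions $n_j$. So the annulus contributes $o(R)$.
We compare with (\ref{lower}), and let $R\to\infty$ and then $\varepsilon\to0$. \fin

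\section{Equivalence of First and Second Order Equations}

\textbf{Theorem 3.} A bounded entire solution of (\ref{nl}) is minimizing if and only if it
becomes a solution of (\ref{ncr}) after a rotation or reflection of the plane.

\textbf{Proof}: Sufficiency is the Bogomol'nyi argument \cite{GT,CHT}. For every Lipschitz $v$,
$$|\nabla v|^2+|G(v)|^2=\big|\db v-\overline{H(v)}\big|^2+2\re\db\big(W(v)\big)+2\det dv.$$
The integrals of the last two terms depend only on the boundary values. So solutions of
(\ref{ncr}) are minimizing, and rotations and reflections preserve the energy.

Conversely, let $w$ be minimizing. We compare it with the function which equals a constant $a$
in $\D_{R-1}$ and is interpolated to $w$ in the remaining annulus. This gives
$$\pi R^2\inf|G(w)|^2\le E(w,R)\le\pi R^2|G(a)|^2+C_aR\qquad (R\ge2).$$
Since $a$ is arbitrary, $|G|$ attains its global minimum on the closure of the range of $w$.
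By the minimum modulus principle this minimum is zero. Taking $a\in Z$, we get
$\int_{\D_R}\Delta U\le CR$. We normalize $U(0)=0$ and $\nabla U(0)=0$, so that $U\ge0$. Then
the mean of $U$ over $|z|=R$ is at most $CR$, and the mean value inequality gives
$U(z)\le C|z|$. A convex function of linear growth has bounded gradient.

Suppose that the conclusion fails. By Corollary 2, $Q_1<0$ and $Q_2<0$ everywhere. So Theorem 2
applies, $P$ is a polygon, and (\ref{short}) is strict on every chord through its interior.
There are two cases.

\textbf{Case 1.} \emph{Either $m\ge4$, or $m=3$ and $\sigma$ maps a point of an open side into
$Z$.} With a suitable numbering there is a point $q\in(q_1,q_2]$ such that $b=\sigma(q)\in Z$
and $(q_m,q)$ lies in the interior of $P$. For $m\ge4$ we take $q=q_2$. Let
$$l=|q-q_1|,\qquad V=l_mn_m+l\,n_1,\qquad e=V/|V|\in N_1.$$
The vector $V$ is $q-q_m$ turned by a right angle. Hence $d(a_m,b)<|V|$.

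We cut the unit disk by the radii $[0,n_j]$ and by three more segments $[0,\varepsilon e]$,
$[\varepsilon e,n_m]$, $[\varepsilon e,n_1]$. The triangle $(0,\varepsilon e,n_m)$ gets the
label $a_m$, and the triangle $(0,\varepsilon e,n_1)$ gets the label $b$. The rest of each
sector $N_j$ keeps the label $a_j$. By (\ref{short}), the weights are bounded as follows:
\begin{center}
\begin{tabular}{c|cccccc}
segment & $[0,n_m]$ & $[\varepsilon e,n_m]$ & $[0,\varepsilon e]$ & $[\varepsilon e,n_1]$
& $[0,n_1]$ & other $[0,n_j]$\\ \hline
bound & $0$ & $l_m$ & $d(a_m,b)$ & $l$ & $l_1-l$ & $l_j$
\end{tabular}
\end{center}
Since $|n-\varepsilon e|=1-\varepsilon\,n\cdot e+O(\varepsilon^2)$ for a unit vector $n$, we get
$$\sum_id_i|\Gamma_i|\le\sum_jl_j+\varepsilon\big(d(a_m,b)-|V|\big)+O(\varepsilon^2).$$
For small $\varepsilon>0$ this contradicts (\ref{part}).

\textbf{Case 2.} \emph{$P$ is a triangle, and $\sigma$ maps no point of an open side into $Z$.}
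Lemma 2 for the partition by three radii, together with (\ref{short}), gives
$d(a_j,a_{j+1})=l_j$ for every $j$. So $\sigma$ preserves distances along each side. Since $p$
is a local isometry outside $Z$, the map $f=p\circ\sigma$ sends each side isometrically onto a
straight segment. Thus $f$ is a $1$-Lipschitz map of $P$ into the Euclidean plane which preserves
the distances between the vertices. After composing $f$ with a Euclidean isometry, we have
$f(q_j)=q_j$. For a convex combination $q=\sum s_jq_j$ we then find
$$|f(q)-q|^2=\sum_js_j\left(|f(q)-q_j|^2-|q-q_j|^2\right)\le0.$$
Hence $|q-q'|=|f(q)-f(q')|\le d(\sigma(q),\sigma(q'))$ for all $q,q'\in P$. This contradicts
the strictness of (\ref{short}). \fin

\chapter{General Solution of Nonlinear Cauchy-Riemann Equations}

\section{Complex of Zeros}

For $a\in Z$ we write $p_a=p(a)$. A nonempty finite set $S\subset Z$ is called a \emph{cell}
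if two conditions hold:
\begin{itemize}
\item the points $p_a$, $a\in S$, are distinct, and all of them are vertices of their convex
hull $P_S$;
\item there is a continuous map $\sigma_S:P_S\to\C$ with $p(\sigma_S(q))=q$, such that
$\sigma_S(p_a)=a$ for $a\in S$, and $\sigma_S(q)\notin Z$ at all other points.
\end{itemize}
Two distinct zeros are \emph{joined} if they form a cell. In this case we call the image of the
segment $[p_a,p_b]$ a \emph{straight arc}. Straight arcs are the trajectories of the bounded
nonconstant one-dimensional solutions of (\ref{ncr}), the kinks \cite{AT,ABC}.

\medskip
\textbf{Lemma 3.} A nonempty finite set $S\subset Z$ is a cell if and only if its elements are
pairwise joined. The map $\sigma_S$ is unique.

\textbf{Proof}: We measure angles in the metric $|G|^2|dw|^2$, so that the full angle at a zero
of multiplicity $k$ is $2\pi(k+1)$. We use Teichm\"uller's form of the Gauss-Bonnet formula
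\cite[\S14]{St}. If a Jordan curve consists of pieces of straight arcs, has interior angles
$\theta_j$ at the junctions of the pieces, and encloses $N$ zeros counted with multiplicity, then
\begin{equation}
\sum_j(\pi-\theta_j)=2\pi(1+N). \label{GB}
\end{equation}

Two straight arcs leaving a point in the same direction coincide, because $p$ is locally
injective outside $Z$. So two distinct straight arcs have finitely many common points and meet
at positive angles. If they had two common points, we would get a Jordan curve with two corners,
which is impossible by (\ref{GB}). In particular, two zeros are joined by at most one straight
arc. Hence two maps $\sigma_S$ agree on the sides of $P_S$. They are lifts of the connected set
$P_S$ without its vertices by a locally injective map, so they agree everywhere.

The elements of a cell are pairwise joined, by restriction of $\sigma_S$ to segments.
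Conversely, let $a,b,c$ be pairwise joined. The three arcs form a Jordan curve, and (\ref{GB})
gives $N=0$ and $\theta_1+\theta_2+\theta_3=\pi$. So $p$ maps this curve one-to-one onto the
boundary of a nondegenerate triangle. By the argument principle, it maps the closed Jordan
domain homeomorphically onto the triangle. Thus $\{a,b,c\}$ is a cell.

Now let $S$ be any pairwise joined set with at least three elements, and let $a\in S$. The arcs
from $a$ to the other elements define points on the circle of directions at $a$. This circle has
length at least $4\pi$, and the mutual distances of these points lie in $(0,\pi)$. Hence they
all lie in an arc of length less than $\pi$. So $p_a$ is a vertex of $P_S$, and this holds for
every $a\in S$. We cut $P_S$ into triangles by the diagonals from one vertex. The maps $\sigma$
of these triangles agree on the diagonals, and together they form $\sigma_S$. \fin

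For two and for three zeros such statements are known \cite{St,KM,AFWY}. We define the
\emph{complex of zeros} as the simplicial complex
$$K(G)=\Big\{(t_a)_{a\in Z}:\ t_a\ge0,\ \ \sum_at_a=1,\ \ \{a:t_a>0\}\mbox{ is a cell}\Big\}.$$
By Lemma 3 it is determined by the graph of kinks alone.

\section{General Solution}

If $w$ solves (\ref{ncr}), then $B=\bar h$, so that $\partial\,p(w)=|h|^2$ and
$\db\,p(w)=\bar AB$. Therefore we can choose the potential with
\begin{equation}
\nabla U=p(w), \label{gradp}
\end{equation}
and it is then defined up to a constant. We introduce
\begin{equation}
S=Z\cap\overline{w(\C)},\qquad c_a=\inf_z\big(U(z)-p_a\cdot z\big)\quad(a\in S), \label{data}
\end{equation}
where the bar denotes closure.

\medskip
\textbf{Theorem 4.} For every bounded entire solution $w$ of (\ref{ncr}), the set $S$ is a cell
and the numbers $c_a$ are finite. Fix the constant in $U$ by $\sum_{a\in S}e^{c_a}=1$, and put
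$t_a=e^{c_a}$ for $a\in S$ and $t_a=0$ otherwise. Then $w\mapsto t$ is a bijection from the set
of all bounded entire solutions onto $K(G)$. If $G$ is a polynomial, it is a homeomorphism for
the topology of locally uniform convergence.

\textbf{Proof}: The constant solutions are the zeros of $G$, and they correspond to the vertices
of $K(G)$. In Steps 1--4 we consider nonconstant solutions and cells with at least two elements.
We write
$$\ell_a=p_a\cdot z+c_a,\qquad L=\max_{a\in S}\ell_a.$$

\emph{Step 1. The set $S$ is a cell.} By (\ref{gradp}), Theorem 2 applies, and
$p(\sigma(q))=q$ on $P$. The set $\sigma(P)$ is the closure of the range of $w$. The vertices of
$P$ are mapped to zeros, for which $c_a$ is finite. By Theorem 1, no point of the relative
interior of $P$ is mapped to a zero. It remains to consider an open side $(p_a,p_b)$ of a
polygon, with outer unit normal $n$.

The functions $U(z+sn)-s\,p_a\cdot n$ do not increase with $s$, and they are bounded below by
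$\max(\ell_a,\ell_b)$. So they converge to a function $U_\infty$ as $s\to\infty$. By compactness,
$w(z+sn)$ converges to the solution $w_\infty=\sigma(\nabla U_\infty)$. We have
$\nabla U_\infty\cdot n=p_a\cdot n$, so that the range of $\nabla U_\infty$ lies in $[p_a,p_b]$.
Since $U_\infty\ge\max(\ell_a,\ell_b)$, this connected range contains the whole open side. Thus
$w_\infty$ is not constant, and by Theorem 1 it omits $Z$. Hence $S$ is a cell, $P=P_S$ and
$\sigma=\sigma_S$.

\emph{Step 2. Scalar equation and barrier.} Now let a cell $S$ and real numbers $c_a$ be given.
On $P=P_S$ we define $F=|G\circ\sigma_S|^2$. Away from the vertices, $\sigma_S$ is a local
inverse of $p$, and $|\nabla F|\le2|G'\circ\sigma_S|$. So $F$ is Lipschitz. We extend it to a
bounded Lipschitz function on the plane by the nearest point projection onto $P$. By (\ref{U}),
the potential of every solution with cell $S$ satisfies
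\begin{equation}
\Delta U=F(\nabla U). \label{scalar}
\end{equation}
Since $F$ is Lipschitz, subsolutions and supersolutions of (\ref{scalar}) obey the comparison
principle on every disk.

Let $r(q)$ be the distance from $q$ to the nearest vertex. If $a$ has multiplicity $k$, then near
$p_a$ the function $F$ is comparable with $r^{2k/(k+1)}$. So for a small $\nu>0$ we have
\begin{equation}
F\ge\kappa\,r^\gamma\ \mbox{ on } P,\qquad \gamma=\frac{\nu+2}{\nu+1}\in(1,2). \label{Flow}
\end{equation}
For $\lambda>0$ we define a function $\Psi\ge L$ by the equation
\begin{equation}
\sum_{a\in S}y_a^\nu=1,\qquad y_a=\left(1+\frac{\Psi-\ell_a}{\lambda}\right)^{-1}. \label{Psi}
\end{equation}
The sum is strictly decreasing in $\Psi$, so $\Psi$ is well defined and smooth. The largest term
is at least $1/|S|$, so $\Psi-L$ is bounded. Along a ray in the open normal cone at $p_a$, all
$y_b$ with $b\ne a$ tend to zero. So $\Psi-\ell_a\to0$ along this ray.

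Let $s_a=y_a^{\nu+1}/\sum_by_b^{\nu+1}$. The denominator is at most one, so that
$y_a\le s_a^{1/(\nu+1)}$. Differentiating (\ref{Psi}) twice, we get
$$q:=\nabla\Psi=\sum_as_ap_a\in P,$$
$$\Delta\Psi=\frac{\nu+1}{\lambda}\sum_as_ay_a|q-p_a|^2
\le\frac{\nu+1}{\lambda}\sum_as_a^\gamma|q-p_a|^2.$$
Let $p_b$ be the vertex nearest to $q$. Using a linear function which has its strict maximum on
$P$ at $p_b$, we see that
\begin{equation}
\sum_{a\ne b}s_a\le C|q-p_b|. \label{vertex}
\end{equation}
Therefore $\Delta\Psi\le C\lambda^{-1}r(q)^\gamma$. By (\ref{Flow}), for large $\lambda$ we have
$\Delta\Psi\le F(\nabla\Psi)$. The choice of $\nu$ and $\lambda$ does not depend on the numbers
$c_a$, and the computation remains valid if some terms are omitted from (\ref{Psi}).

\emph{Step 3. Existence.} Equation (\ref{scalar}) has a solution $U_R$ in $\D_R$ with boundary
values $L$. Indeed, let $L_R$ be the harmonic extension of these values, and let $\Delta^{-1}$ be
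the solution operator with zero boundary values. The map
$v\mapsto\Delta^{-1}F(\nabla L_R+\nabla v)$ is continuous on $C^1$ of the closed disk and has
precompact range. By Schauder's theorem it has a fixed point $v$, and we take $U_R=L_R+v$.

Every $\ell_a$ solves (\ref{scalar}), so $L\le U_R\le\Psi$. By interior estimates a sequence of
the $U_R$, $R\to\infty$, converges locally in $C^2$ to an entire solution $U$, and
\begin{equation}
L\le U\le\Psi. \label{sandwich}
\end{equation}
By comparison on disks, $U$ is the smallest entire supersolution lying above $L$.

Let $\beta(\xi)=\max_{q\in P}q\cdot\xi$. The function $U(z-\xi)+\beta(\xi)$ is a solution lying
above $L$, so it lies above $U(z)$. This holds for all $\xi$, and hence $\nabla U\in P$.

Next, $\nabla U$ omits the vertices. To see this, let $e$ be a unit vector in the open normal
cone at $p_a$, and let $v=(p_a-\nabla U)\cdot e\ge0$. Since $F(\nabla U)$ is locally Lipschitz,
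$v$ has locally square integrable second derivatives, and $|\Delta v|\le C|\nabla v|$ almost
everywhere. If $v$ had a zero, the strong maximum principle \cite[Theorem 9.6]{GiT} would give
$\nabla U\equiv p_a$. This contradicts $U\ge L$.

So $w=\sigma_S(\nabla U)$ is a bounded $C^1$ function, $H(w)\ne0$ and $W(w)=\partial U$. Applying
$\db$, we get
$$H(w)\,\db w=\Delta U=|H(w)|^2,$$
which is (\ref{ncr}). By (\ref{sandwich}), the convex function $U$ differs from $L$ by a bounded
function, so the closure of the range of $\nabla U$ is $P$. Also $\inf(U-\ell_a)=0$ for every
$a\in S$. Thus $w$ has the prescribed data (\ref{data}).

\emph{Step 4. Uniqueness.} Let $U_1$ and $U_2$ be the potentials of two solutions with the same
$S$ and $c_a$. Both are convex, solve (\ref{scalar}) and lie above $L$. For $\theta>1$ we put
$V(z)=\theta\,U_2(z/\theta)$. Then
$$\Delta V=\theta^{-1}F(\nabla V),\qquad V\ge\max_a(p_a\cdot z+\theta c_a).$$
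Since $U_1(z)\le U_1(0)+\beta(z)$, the number $M=\sup(U_1-V)$ is finite. Let $z_j$ be a maximum
point of $U_1-V-j^{-1}(1+|z|^2)^{1/2}$. At these points
$$U_1-V\to M,\qquad |\nabla U_1-\nabla V|\le1/j,\qquad \Delta U_1-\Delta V\le2/j.$$
We may assume that $q_j=\nabla U_1(z_j)$ converges to a point $q\in P$. The last two inequalities
give $(1-\theta^{-1})F(q)\le0$. So $q$ is a vertex $p_b$.

We write $q_j=\sum_as_{a,j}p_a$ as a convex combination. By (\ref{vertex}), $s_{b,j}\to1$. For any
fixed point $z'$ we have
$$U_1(z_j)\le U_1(z')+q_j\cdot(z_j-z'),\qquad V(z_j)\ge q_j\cdot z_j+\theta\sum_as_{a,j}c_a.$$
Subtracting and passing to the limit, we find $M\le U_1(z')-p_b\cdot z'-\theta c_b$. The infimum
over $z'$ gives
$$M\le(1-\theta)c_b\le(\theta-1)\max_a|c_a|.$$
As $\theta\to1$ we get $U_1\le U_2$, and by symmetry $U_1=U_2$. Since $w=\sigma_S(\nabla U)$, the
two solutions coincide.

\emph{Step 5. Continuity.} Let $t^j\to t$ in the closed simplex of a cell $S$. For a point $t$ of
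this simplex, with support $T\subset S$, we define $L_t$ and $\Psi_t$ by omitting the terms with
$t_a=0$, with $\nu$ and $\lambda$ chosen for $S$. These functions depend continuously on $t$.
Since $\sigma_T$ is the restriction of $\sigma_S$, Steps 2--4 show that the potentials $U_j$
corresponding to $t^j$ satisfy $L_{t^j}\le U_j\le\Psi_{t^j}$.

By compactness, every subsequence of the corresponding solutions has a further subsequence
converging to a solution $w=\sigma_S(\nabla U)$ with $L_t\le U\le\Psi_t$. As at the end of
Step 3, this solution has the data $t$. So the inverse of our bijection is continuous on every
simplex. For a polynomial $K(G)$ is a finite complex, and a continuous bijection from a compact
space onto a Hausdorff space is a homeomorphism. \fin

The translation $w(z)\to w(z+\xi)$ replaces $c_a$ by $c_a+p_a\cdot\xi$, up to a common constant.
Combining Theorems 2--4 with Corollary 1, we obtain the following classification.

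\medskip
\textbf{Corollary 3.} Let $G$ be any polynomial of degree at least two. The entire solutions of
(\ref{ncr}), with no condition at infinity, are exactly:
\begin{enumerate}
\item the zeros of $G$;
\item for every two joined zeros, one kink and its translates;
\item for every set $S$ of $m\ge3$ pairwise joined zeros, a family of junctions with $m-1$ real
parameters, or $m-3$ parameters modulo translations. Each junction is a diffeomorphism of the
plane onto the interior of $\sigma_S(P_S)$, and $p(w)$ is a diffeomorphism onto the interior of
$P_S$. Along the outer normal of every side of $P_S$ the junction converges to a kink.
\end{enumerate}
The minimizing solutions of (\ref{nl}) are exactly these solutions composed with rotations and
reflections of the plane. For any nonconstant entire $G$ the same holds in the class of bounded
solutions.

\section{Examples}

\textbf{Example 1.} For $G=w^n$, $n\ge2$, the complex is one point, and $w=0$ is the only entire
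solution of (\ref{ncr}). For $G=e^w$ the complex is empty, and there is no bounded entire solution.
For $G=w$, the function $w=\sinh x$ solves (\ref{nl}) and violates (\ref{est}). So boundedness
cannot be dropped in Theorem 1.

\medskip
\textbf{Example 2.} Let $H$ be real on the real axis and have only real zeros, of any
multiplicities, for instance $H=\sin w$. We choose $W$ real on the real axis, so that it is real
on every straight arc. If such an arc left the axis, a piece of it together with a real segment
would bound a domain with $\operatorname{Im}W=0$ on the boundary. This is impossible by the
maximum principle. So only neighboring zeros are joined, and every bounded minimizing solution
is constant or one-dimensional.

\medskip
\textbf{Example 3.} Let $H=1-w^n$, $n\ge2$, and $W=w-w^{n+1}/(n+1)$. In the open unit disk
$\re W'>0$, so $W$ is injective on the closed disk. On the unit circle $|W|\ge n/(n+1)$, and
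$W(0)=0$. So the image contains the closed disk of radius $n/(n+1)$. The critical values
$W(a)=na/(n+1)$, $a^n=1$, lie on its boundary. Hence every nonempty set of roots of unity is a
cell. The space of all entire solutions of
$$\db w=1-\bar w^n$$
is homeomorphic to the closed simplex of dimension $n-1$. For $n=2$ this is the segment formed by
the kinks $\tanh(x-x_0)$ and their limits $\pm1$.

\medskip
\textbf{Example 4.} For $n=4$ the simplex is a tetrahedron. Its faces are triple junctions, and
its interior consists of minimizing solutions with four phases in four right angles. With the
zeros numbered cyclically, these solutions are classified modulo translations by one real number
$$\chi=c_1-c_2+c_3-c_4.$$
The points of $K(G)$ proportional to $(1,1,1,e^{-\chi})$ and to $(1,e^{-\chi},1,1)$ give two
translates of one solution. As $\chi\to+\infty$ they converge to two different triple junctions.
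So the four-junction splits into two triple junctions which move apart.

\chapter{About Earlier Results On Junctions}

\section{Solution of Ao, Fei, Wei and Yan}

In \cite[Theorem 1.1 and Corollary 2.4]{AFWY}, Corollary 3 is proved for a cubic polynomial with
distinct, pairwise joined zeros and noncollinear critical values. This is the case in which $G$
is cubic and $K(G)$ is one triangle. For that case their paper already contains the bound of
Corollary 1, the reduction to the scalar equation (\ref{scalar}), its solution on disks between
barriers, the monotone limit along a side, and the convexity of the potential of the junction.
Steps 1--3 in the proof of Theorem 4 extend this scheme. Their barriers are logarithms of sums of
exponentials, and (\ref{Psi}) replaces them in order to include multiple zeros.

Their classification of minimizers starts from the possible limits at infinity for three wells.
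Here it follows from the identities (\ref{key}) and (\ref{metric}), which hold for all solutions
and do not depend on the number of wells. In particular, Theorem 1 applies also to solutions
which are not minimizing. The results of \cite{AFWY} on Jacobi fields and on perturbations of
the potential are not covered by the present paper. Neither is the classification of Geng
\cite{Ge}, which concerns a three-well potential of a different form.

\section{Junctions with More Than Three Phases}

Alikakos, Fusco and Geng \cite{AFG} constructed minimizing four-junctions for a class of
four-well potentials, when the calibration inequalities of Lawlor and Morgan \cite{LM} for
opposite phases are strict. For the case of equality they left open the existence of a minimizing
four-phase solution, and of a family with separated triple junctions. The potential $|1-w^4|^2$
belongs to the case of equality, since its distances $d$ are those between the vertices of a
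square. Example 4 answers both questions affirmatively for this potential. Junctions for the
potentials of Example 3 were studied earlier by numerical and large $n$ methods \cite{SV}.

\section{Image of a Solution}

As recalled in \cite{AFWY}, Kapranov, Kontsevich and Soibelman \cite{KKS} suggested that an
instanton composed with the superpotential is a bijection onto the interior of a polygon. For
one complex field, Khan and Moore conjectured that the instanton is a bijection onto the region
bounded by the kink trajectories. Both statements are proved in \cite{AFWY} in the cubic case.
Corollary 3 proves them for one field with the standard kinetic term, for every polynomial
superpotential and any number $m\ge3$ of ends.

\chapter{Conclusions}

For every nonconstant entire function $G$ we have proved a sharp gradient estimate for bounded
entire solutions of the Nonlinear Laplace equation. Its equality case is the Nonlinear
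Cauchy-Riemann equation, up to rotation and reflection, and this case occurs exactly for
minimizing solutions. The general bounded entire solution of the first order equation is given
by the complex of zeros $K(G)$, which is determined by the kinks alone. For polynomials of degree
at least two these results need no condition at infinity.

The proofs use essentially that both $z$ and $w$ are single complex variables. Systems with
several complex fields, and the classification of solutions which are not minimizing, are not
treated here.

\end{document}
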